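\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Nv}{\mathrm{N}v}
\newcommand{\Lap}{\Delta_{\mathrm{hyp}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{Isogenous reductions of elliptic curves and values of modular polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Charles proved that two elliptic curves over a number field have geometrically isogenous reductions at infinitely many places. David, Fu and Wang recently showed that there are $\gg(\log\log x)^{\eta}$ such places of norm at most $x$, for every $\eta<1/2$. We raise this bound to $\log x/\log\log x$, for every pair of curves over every number field. The places in question divide the values $\Phi_N(\alpha,\beta)$ of the modular polynomials at the two $j$-invariants, and we also study these values one degree at a time. For non-isogenous curves with totally real $j$-invariants, not both with complex multiplication, we prove an asymptotic formula which holds for every prime power $N$. For another class of pairs the formula holds for every $N$. In that case only finitely many $j$-invariants isogenous to $\beta$ differ from $\alpha$ by a unit, a statement which was known when $\alpha$ is a singular modulus.
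\end{abstract}

\section{Introduction and statement of results}

\subsection{Primes of isogenous reduction}

By a theorem of Elkies \cite{El87}, an elliptic curve over $\Q$ has infinitely many supersingular primes. In \cite{Ch18} Charles found a counterpart for pairs of curves. Let $E_1$ and $E_2$ be elliptic curves over a number field $K$. Let $\pi_{E_1,E_2}(x)$ be the number of finite places $v$ of $K$, of norm $\Nv\leq x$, at which both curves have good reduction and the reductions are isogenous. Here and below, isogenies and complex multiplication (CM) are taken over an algebraic closure. Charles proved that $\pi_{E_1,E_2}(x)$ tends to infinity.

This leaves the question of the rate of growth. For non-isogenous curves without CM, heuristics of Lang--Trotter type suggest the order $\sqrt{x}/\log x$. The best lower bound we know of is due to David, Fu and Wang \cite{DFW26}, who proved that
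\begin{equation}\label{DFW}
\pi_{E_1,E_2}(x)\gg(\log\log x)^{\eta}\qquad\text{for every }\eta<1/2.
\end{equation}

\subsection{Values of modular polynomials}

Let $\alpha$ and $\beta$ be the $j$-invariants of $E_1$ and $E_2$, and suppose that the curves are not isogenous. Let $\Phi_N\in\Z[X,Y]$ be the modular polynomial for cyclic isogenies of degree $N$. Its degree in each variable is $\psi(N)=N\prod_{p\mid N}(1+1/p)$, and $\Phi_N(\alpha,\beta)\neq0$. We call a finite place $v$ \emph{integral} if $\alpha$ and $\beta$ are both integral at $v$, and we put
\begin{equation}\label{def I}
I_v(N)=\ord_v\bigl(\Phi_N(\alpha,\beta)\bigr)\log\Nv,\qquad I(N)=\sum_{v\ \mathrm{integral}}I_v(N).
\end{equation}
Thus $I(N)$ is a weighted count of the places at which the two curves become $N$-isogenous.

The work of Cohen \cite{Co84} and Autissier \cite{Au03} shows that the sum of $I(N)$ and certain archimedean terms is asymptotic to $6[K:\Q]\psi(N)\log N$. The difficulty is that a single place, finite or infinite, might account for the whole sum. This would happen if a root of $\Phi_N(X,\beta)$ were extremely close to $\alpha$ at that place. The proofs in \cite{Ch18} and \cite{DFW26} avoid the difficulty by discarding an unspecified set of degrees $N$.

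It is a separate problem to treat a prescribed degree. Following Habegger's theorem on singular units \cite{Ha15}, Schmid \cite{Sc19} proved that if $E_1$ has CM and $E_2$ does not, then $\beta'-\alpha$ is an algebraic unit for only finitely many $j$-invariants $\beta'$ of curves isogenous to $E_2$. We know of no earlier result of this kind for two non-isogenous curves without CM.

\subsection{Our main results}

Implied constants may depend on $K$, $E_1$ and $E_2$ unless we say otherwise. The first theorem has no hypotheses on the curves.

\begin{theorem}\label{thm:count}
Let $E_1$ and $E_2$ be elliptic curves over a number field $K$. For all sufficiently large $x$,
$$
\pi_{E_1,E_2}(x)\gg\frac{\log x}{\log\log x}.
$$
\end{theorem}

In the essential case, we show that the numbers $\Phi_N(\alpha,\beta)$ with $X<N\leq2X$ have together $\gg X$ distinct prime divisors. So the bound has the order one would obtain if every degree $N$ were known to contribute a new prime. Taking for $E_1$ a curve with CM gives the following improvement of Corollary 1.2 of \cite{DFW26}.

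\begin{corollary}\label{cor:field}
Let $E$ be an elliptic curve over a number field and let $L$ be an imaginary quadratic field. For large $x$, there are $\gg_{E,L}\log x/\log\log x$ places of good reduction and of norm at most $x$ at which $L$ embeds in the geometric endomorphism algebra of the reduction of $E$.
\end{corollary}

The second theorem concerns individual degrees. Put
\begin{equation}\label{main term}
\mathcal M(N)=[K:\Q]\,\psi(N)\bigl(6\log N-12\lambda_N+12h(E_1)+12h(E_2)+c_0\bigr).
\end{equation}
Here $\lambda_N=O(\log\log3N)$ is the elementary sum \eqref{lambda}, $h$ is the stable Faltings height normalized as in \eqref{height}, and $c_0$ is the absolute constant \eqref{c0}.

\begin{theorem}\label{thm:formula}
Suppose that $E_1$ and $E_2$ are not isogenous and that $E_2$ does not have CM. The formula
\begin{equation}\label{asymptotic}
I(N)=\mathcal M(N)+O\bigl(N^{24/25}\bigr)
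\end{equation}
holds in each of the following cases.
\begin{enumerate}
\item[\rm(i)] The numbers $\alpha$ and $\beta$ are totally real, and $N$ is divisible by a prime power larger than $C_0\sqrt N$, where $C_0$ depends only on the curves. This includes every large prime power $N$.
\item[\rm(ii)] Under each embedding of $K$ in $\C$, both curves admit an isogeny to their own complex conjugate, and the product of the degrees of these two isogenies is not a square. In this case $N$ is arbitrary.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:units}
For curves as in case {\rm(ii)}, there are only finitely many $j$-invariants $\beta'$ of curves isogenous to $E_2$ such that $\beta'-\alpha$ is an algebraic unit. For curves as in case {\rm(i)}, the same holds among the curves joined to $E_2$ by an isogeny of prime power degree, the prime being allowed to vary.
\end{corollary}

The proof of Theorem \ref{thm:count} follows the strategy of \cite{Ch18}. As in Shankar and Tang \cite{ST20} and in \cite{DFW26}, we sum over $N$ and count points in lattices of isogenies modulo powers of a prime. The new step concerns lattices of rank two. If such a lattice contains many isogenies, then it contains one of small degree $N'$, and its whole contribution can be charged to the value of the modular polynomial of level $N'$. Each place is charged to boundedly many degrees $N'$, so a small set of places cannot carry the total. Theorem \ref{thm:formula} rests on a different observation. An approximate isogeny, combined with complex conjugation, produces an approximate endomorphism of $E_2$, to which a transcendence measure applies.

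These results do not close either problem. Theorem \ref{thm:count} is far from the expected order of growth. We do not prove \eqref{asymptotic} for all pairs and all $N$, and section \ref{sec:remaining} describes the obstacle.

\subsection{Outline of the paper}

Section 2 fixes notation and states the results which we quote. Section 3 evaluates $I(N)$ by averaging a Green's function over a Hecke orbit. Section 4 bounds the contribution of one finite place, uniformly in the place. The theorems and corollaries are proved in section 5, and section 6 contains examples.

\section{Background material}

\subsection{Basic notation}

Let $\Gamma=\mathrm{SL}(2,\Z)$ act on the upper half-plane $\HH$. We write $\dist$, $\nabla$ and $\Lap$ for the hyperbolic distance, gradient and Laplacian, and $\mu$ for the hyperbolic probability measure on $\Gamma\backslash\HH$. A real matrix of negative determinant acts on $\tau\in\HH$ by applying its fractional linear transformation to $\bar\tau$. In this way $\mathrm{GL}(2,\R)$ acts by isometries. The adjugate of a matrix $\gamma$ is denoted by $\gamma^*$.

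Let $\mathcal C_N$ be the set of integer matrices $\bigl(\begin{smallmatrix}a&b\\0&d\end{smallmatrix}\bigr)$ with $ad=N$, $0\leq b<d$ and $\gcd(a,b,d)=1$. It has $\psi(N)$ elements, and
\begin{equation}\label{Phi product}
\Phi_N(X,j(w))=\prod_{\gamma\in\mathcal C_N}\bigl(X-j(\gamma w)\bigr).
\end{equation}
For given $a$ and $d$ there are $d\prod_{p\mid\gcd(a,d)}(1-1/p)$ values of $b$. It follows that $\sum_{\mathcal C_N}a/d=\psi(N)$ and that $\sum_{\mathcal C_N}\log a=\psi(N)\lambda_N$, where
\begin{equation}\label{lambda}
\lambda_N=\sum_{p^k\Vert N}\frac{p^k-1}{p^{k-1}(p^2-1)}\log p\ll\log\log3N;
\end{equation}
compare \cite{Au03}. The sum of the divisors of $N$ is $\sigma(N)=\sum_{m^2\mid N}\psi(N/m^2)$.

Put $D=[K:\Q]$ and $|x|_v=\Nv^{-\ord_v(x)}$. Let $\Delta$ be the normalized cusp form of weight $12$ and let $\Vert\Delta(\tau)\Vert=(\mathrm{Im}\,\tau)^6|\Delta(\tau)|$. For an elliptic curve $E$ over $K$ and an embedding $\iota:K\to\C$, choose $\tau_\iota\in\HH$ with $j(\tau_\iota)=\iota(j_E)$. Then
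\begin{equation}\label{height}
h(E)=\frac1{12D}\Bigl(\sum_{v\nmid\infty}\log^+|j_E|_v-\sum_\iota\log\Vert\Delta(\tau_\iota)\Vert\Bigr)
\end{equation}
is the stable Faltings height up to an additive absolute constant. We write $z_\iota$ and $w_\iota$ for the points $\tau_\iota$ belonging to $E_1$ and $E_2$.

\subsection{Rohrlich's formula and Hecke operators}

Rohrlich's modular version of Jensen's formula \cite{Ro84}, applied to a modular function with one zero and one pole, states that
\begin{equation}\label{Rohrlich}
\int_{\Gamma\backslash\HH}\log\left|\frac{j(\tau)-j(z)}{j(\tau)-j(z')}\right|d\mu(\tau)=\log\Vert\Delta(z')\Vert-\log\Vert\Delta(z)\Vert\qquad(z,z'\in\HH).
\end{equation}

For a $\Gamma$-invariant function $f$ put $T_Nf(w)=\psi(N)^{-1}\sum_{\gamma\in\mathcal C_N}f(\gamma w)$. On the functions of mean zero in $L^2(\mu)$, the operator $T_N$ has norm $O(N^{-1/4})$; see \cite{COU01}, and \cite{Ki03} for a stronger bound towards the Ramanujan conjecture than is needed here. The operator commutes with $\Lap$, and the local Sobolev inequality gives $|F(w)|\ll_w\Vert F\Vert_2+\Vert\Lap F\Vert_2$. Hence, for smooth $f$ with compact support modulo $\Gamma$,
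\begin{equation}\label{smooth equidistribution}
T_Nf(w)=\int f\,d\mu+O_w\Bigl(N^{-1/4}\bigl(\Vert f\Vert_\infty+\Vert\Lap f\Vert_\infty\bigr)\Bigr).
\end{equation}

\subsection{Curves without complex multiplication}\label{sec:nonCM}

Let $E$ be an elliptic curve over $K$ without CM. We use three known results.

First, the image of the Galois representation on the torsion of $E$ is open in $\mathrm{GL}(2,\widehat\Z)$, by Serre \cite{Se72}.

Second, if $E'$ is joined to $E$ by a cyclic isogeny of degree $N$, then $h(E')=\frac12\log N+O_E(\log\log3N)$, by Szpiro and Ullmo \cite{SU99}. In particular, the Weil height of $j_{E'}$ tends to infinity with $N$.

Third, suppose that $w\in\HH$ is not imaginary quadratic and that $j(w)$ is algebraic. By Theorem I of Masser \cite{Ma75}, there is a constant $C=C(w)$ such that
\begin{equation}\label{Masser}
|w-\xi|\geq\exp\bigl(-C(\log H)^4\bigr)
\end{equation}
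for all $H\geq3$ and all algebraic numbers $\xi$ of degree at most two and naive height at most $H$.

\subsection{Lifting isogenies}\label{sec:lifting}

Let $v$ be a place where $E_1$ and $E_2$ have good reduction. Let $p$ be its residue characteristic and $e$ its ramification index. Let $W$ be the completed maximal unramified extension of the ring of integers of $K_v$, with uniformizer $\varpi$. For $n\geq1$ put
$$
W_n=W/\varpi^nW,\qquad H_n=\Hom_{W_n}(E_2,E_1).
$$
Reduction is injective, so $H_1\supseteq H_2\supseteq\cdots$. The degree is a positive definite quadratic form on $H_1$. The rank of $H_1$ is at most four, and it exceeds two only if both reductions are supersingular.

Put $\Psi_N=\prod_{m^2\mid N}\Phi_{N/m^2}$. On the universal deformation space of a pair of elliptic curves in characteristic $p$, the function $\Psi_N(j,j')$ factors into the equations of the loci to which the isogenies of degree $N$, taken up to sign, extend. This holds whether or not $p$ divides $N$; see Gross and Keating \cite{GK93} and section 4 of \cite{Go07}. Evaluating at the point given by $E_1$ and $E_2$, we get
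\begin{equation}\label{GK}
J_v(N):=\ord_v\bigl(\Psi_N(\alpha,\beta)\bigr)\log\Nv=\frac{\log\Nv}{2}\sum_{n\geq1}\#\{\varphi\in H_n:\deg\varphi=N\}.
\end{equation}
We have $J_v(N)=\sum_{m^2\mid N}I_v(N/m^2)$, and in particular $J_v(N)=I_v(N)$ for squarefree $N$.

Finally, let $n_0=\ord_v(2p)$, so that $n_0\leq2e$. The ideal $2pW$ has topologically nilpotent divided powers. By Grothendieck--Messing theory (Chapter V of \cite{Me72}), each $\varphi\in H_{n_0}$ induces a linear map $H^1_{\mathrm{dR}}(E_1/W)\to H^1_{\mathrm{dR}}(E_2/W)$, and $\varphi$ lifts to $W_n$ exactly when this map respects the Hodge lines modulo $\varpi^n$. The relevant matrix entry is an additive map $o:H_{n_0}\to W$ such that
\begin{equation}\label{GM}
H_n=\{\varphi\in H_{n_0}:\ord_v o(\varphi)\geq n\}\qquad(n\geq n_0).
\end{equation}

\section{The Green's function on a Hecke orbit}

In sections 3 and 4 we assume that $E_1$ and $E_2$ are not isogenous and that $E_2$ does not have CM.

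\subsection{A factorization}

For $z\in\HH$ define
$$
g_z(\tau)=\log\bigl(\Vert\Delta(z)\Vert\,\Vert\Delta(\tau)\Vert\,|j(z)-j(\tau)|\bigr).
$$
Up to normalization, this is the constant term at $s=1$ of the resolvent kernel of $\Lap$; see section 5 of \cite{GZ85}. It has a logarithmic singularity on the orbit $\Gamma z$, its Laplacian is constant elsewhere, and it equals $6\log\mathrm{Im}\,\tau+O_z(1)$ near the cusp. By \eqref{Rohrlich}, the number
\begin{equation}\label{c0}
c_0=\int_{\Gamma\backslash\HH}g_z\,d\mu
\end{equation}
does not depend on $z$.

The function $T_N\log\Vert\Delta\Vert-\log\Vert\Delta\Vert$ is harmonic and $\Gamma$-invariant. Since $\sum_{\mathcal C_N}a/d=\psi(N)$, it tends at the cusp to
$$
\frac6{\psi(N)}\sum_{\mathcal C_N}\log\frac ad=-6\log N+12\lambda_N,
$$
and so it equals this constant. Combining this with \eqref{Phi product} gives
\begin{equation}\label{arch identity}
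\frac{\log|\Phi_N(j(z),j(w))|}{\psi(N)}=6\log N-12\lambda_N-\log\Vert\Delta(z)\Vert-\log\Vert\Delta(w)\Vert+T_Ng_z(w).
\end{equation}

\subsection{Equidistribution with a logarithmic singularity}

Let $\rho_N(z,w)$ be the minimum of $\dist(z,\gamma w)$ over all primitive integer matrices $\gamma$ of determinant $N$. For fixed $z$, let $u(\tau)$ be the distance from $\tau$ to $\Gamma z$, and let $y(\tau)=\max_{\gamma\in\Gamma}\mathrm{Im}\,\gamma\tau$.

\begin{lemma}\label{lem:equi}
Fix $z,w\in\HH$. Let $f$ be $\Gamma$-invariant and smooth outside $\Gamma z$, and suppose that
$$
|f|\ll1+\log^+(1/u)+\log^+y,\qquad|\nabla f|\ll1+1/u,\qquad|\Lap f|\ll1
$$
there. If $\rho_N=\rho_N(z,w)>0$, then
$$
T_Nf(w)=\int f\,d\mu+O_{f,z,w}\Bigl(N^{-1/20}\bigl(\log2N+\log^+(1/\rho_N)\bigr)\Bigr).
$$
\end{lemma}

\begin{proof}
For $\gamma\in\mathcal C_N$ we have $y(\gamma w)\ll N$ and $u(\gamma w)\geq\rho_N$. Therefore
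\begin{equation}\label{pointwise}
|f(\gamma w)|\ll\log2N+\log^+(1/\rho_N),
\end{equation}
and we may assume that $N$ is large. Put $\varepsilon=N^{-1/20}$. Choose a smooth $\Gamma$-invariant function $\chi$ with values in $[0,1]$ which vanishes where $u\leq\varepsilon$ or $y\geq2/\varepsilon$, and equals one where $u\geq2\varepsilon$ and $y\leq1/\varepsilon$. We can arrange that $|\nabla\chi|\ll\varepsilon^{-1}$ and $|\Lap\chi|\ll\varepsilon^{-2}$.

Both $\chi f$ and $\Lap(\chi f)$ are $O(\varepsilon^{-2}\log N)$. Also $\int(1-\chi)\,d\mu\ll\varepsilon$ and $\int(1-\chi)|f|\,d\mu\ll\varepsilon\log N$. Since $N^{-1/4}\varepsilon^{-2}\leq\varepsilon$, formula \eqref{smooth equidistribution} applied to $\chi f$ and to $\chi$ gives
$$
T_N(\chi f)(w)=\int f\,d\mu+O(\varepsilon\log N),\qquad T_N(1-\chi)(w)\ll\varepsilon.
$$
The second estimate and \eqref{pointwise} bound the remaining term $T_N((1-\chi)f)(w)$.
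\end{proof}

The hypotheses of the lemma hold for $f=g_z$ and for $f=\frac12\log\bigl(1+|j-j(z)|^{-2}\bigr)$, as one sees from the expansions of $j$ and $\Delta$ at $z$ and at the cusp.

\subsection{The global formula}

Given $C>0$, we say that $N$ is \emph{$C$-regular} if
$$
\rho_N(z_\iota,w_\iota)\geq\exp\bigl(-C(\log3N)^4\bigr)\qquad\text{for every embedding }\iota.
$$

\begin{proposition}\label{prop:global}
For every $N$ we have $I(N)\ll\psi(N)\log2N$. If $N$ is $C$-regular, then
$$
I(N)=\mathcal M(N)+O_C\bigl(N^{24/25}\bigr).
$$
\end{proposition}

\begin{proof}
We first show that each of the finitely many non-integral places $v$ satisfies
\begin{equation}\label{nonintegral}
\log|\Phi_N(\alpha,\beta)|_v=\psi(N)\bigl(\log^+|\alpha|_v+\log^+|\beta|_v\bigr)+O(N^{2/3}).
\end{equation}
If one of $\alpha,\beta$ is integral at $v$, this holds with no error, because $\Phi_N$ is monic up to sign in each variable.

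Otherwise let $q_1,q_2$ be the Tate parameters of the two curves, and put $A=\log|\alpha|_v$ and $B=\log|\beta|_v$. Regard $j$ as a series in $q$. Then \eqref{Phi product} is an identity of series, and it shows that the roots of $\Phi_N(X,\beta)$ are values $j(q')$, indexed by $\mathcal C_N$, with $q'^{\,d}=q_2^a$. Since $j=q^{-1}+744+\cdots$ has integer coefficients, $|j(q_1)-j(q')|_v=|q_1^{-1}-q'^{-1}|_v$. The logarithm of this number is $\max(A,Ba/d)$ unless $a/d=A/B$.

In that case write $A/B=r/s$ in lowest terms. The unit $t=q_1^s/q_2^r$ is not a root of unity, because the curves are not isogenous. Distinct roots of unity are $v$-adically separated by a fixed distance, so $t$ has positive distance from the set of all of them. Now $(q_1/q')^s$ is $t$ times a root of unity, whence
$$
1\geq|1-q_1/q'|_v\geq|1-(q_1/q')^s|_v\gg1.
$$
In all cases, therefore, $\log|j(q_1)-j(q')|_v=A+Ba/d+O(\min(1,a/d))$. The errors sum to $O\bigl(\sum_{ad=N}\min(a,d)\bigr)=O(N^{2/3})$, which proves \eqref{nonintegral}.

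By the product formula, $I(N)$ is the sum of $\log|\Phi_N(\alpha,\beta)|$ over the embeddings $\iota$ and the non-integral places. Using \eqref{height}, \eqref{arch identity} and \eqref{nonintegral}, we find
$$
I(N)=\mathcal M(N)+\psi(N)\sum_\iota\bigl(T_Ng_{z_\iota}(w_\iota)-c_0\bigr)+O(N^{2/3}).
$$
The inequality $g_z\leq6\log^+y+O_z(1)$ gives the first assertion, and Lemma \ref{lem:equi} gives the second.
\end{proof}

\subsection{Approximate endomorphisms}

\begin{lemma}\label{lem:displacement}
Let $w=w_\iota$. There is a constant $C_1$ such that every non-scalar integer matrix $\delta$ of positive determinant satisfies
$$
\dist(\delta w,w)\geq\exp\bigl(-C_1(\log(3\det\delta))^4\bigr).
$$
\end{lemma}

\begin{proof}
Write $\delta=\bigl(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\bigr)$ and $M=\det\delta$. We may assume that $\dist(\delta w,w)\leq1$. Then $\delta/\sqrt M$ lies in a fixed compact subset of $\mathrm{SL}(2,\R)$, so the entries of $\delta$ are $O(\sqrt M)$. The integer polynomial $P(T)=cT^2+(d-a)T-b$ is not zero, and
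$$
|P(w)|=|cw+d|\,|\delta w-w|\ll\sqrt M\,\dist(\delta w,w).
$$
It has at most two roots, each of degree at most two and of height $O(\sqrt M)$. Factor $P$ and apply \eqref{Masser} to each root.
\end{proof}

The next lemma is a form of the gap argument of \cite{Ch18}, in which two approximate isogenies are composed.

\begin{lemma}\label{lem:gap}
There is a constant $C$ such that, for every $X\geq1$, at most $D$ integers in $(X,2X]$ fail to be $C$-regular.
\end{lemma}

\begin{proof}
Fix $\iota$. Let $N\neq N'$ lie in $(X,2X]$, and let $\gamma$ and $\gamma'$ be primitive matrices which attain $\rho_N$ and $\rho_{N'}$. They are not proportional, so $\delta=\gamma^*\gamma'$ is not scalar. We have $\det\delta\leq4X^2$ and
$$
\dist(\delta w_\iota,w_\iota)=\dist(\gamma'w_\iota,\gamma w_\iota)\leq\rho_N+\rho_{N'}.
$$
By Lemma \ref{lem:displacement}, if $C$ is large then the regularity condition at $\iota$ cannot fail for both $N$ and $N'$.
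\end{proof}

\section{Lattices of isogenies}

We keep the notation of section \ref{sec:lifting}. For a subgroup $\Lambda$ of $H_1$, let $\det\Lambda$ be the Gram determinant of the pairing $(\varphi,\varphi')=\deg(\varphi+\varphi')-\deg\varphi-\deg\varphi'$ on a basis of $\Lambda$. It is a positive integer.

\subsection{Rank three and rank four}

In \cite{DFW26} the simultaneous lifting of three isogenies is controlled by a length formula of Kudla and Rapoport. For us an elementary congruence suffices.

\begin{lemma}\label{lem:high rank}
If $\Lambda\subseteq H_n$ has rank $r\geq3$, then $\det\Lambda\geq p^{n(r-2)/e}$.
\end{lemma}

\begin{proof}
Choose generators $\omega_1,\omega_2$ of the invariant differentials of $E_1,E_2$ over $W$. For $\varphi\in H_n$, with dual $\hat\varphi$, define $a(\varphi),b(\varphi)\in W_n$ by $\varphi^*\omega_1=a(\varphi)\omega_2$ and $\hat\varphi^*\omega_2=b(\varphi)\omega_1$. The maps $a$ and $b$ are additive, and $\hat\varphi\varphi=[\deg\varphi]$ gives $a(\varphi)b(\varphi)=\deg\varphi$ in $W_n$. Hence
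$$
(\varphi,\varphi')=a(\varphi)b(\varphi')+a(\varphi')b(\varphi)\qquad\text{in }W_n.
$$
Lift the values of $a$ and $b$ on a basis of $\Lambda$ to $W$. Then the Gram matrix is the sum of a matrix over $W$ of rank at most two and a matrix divisible by $\varpi^n$. Expanding the determinant by columns shows that $\ord_v(\det\Lambda)\geq n(r-2)$.
\end{proof}

\subsection{Rank two}

\begin{lemma}\label{lem:rank two}
Let $\Pi$ be a plane in $H_1\otimes\Q$, and put $\Lambda_n=H_n\cap\Pi$. Let $\mathcal L$ be the set of $n\geq1$ for which $\Lambda_n$ contains two independent elements of degree at most $2X$. There is a set $\mathcal N$ of at most $2e$ positive integers, none exceeding $2X$, such that
$$
\sum_{n\in\mathcal L}\frac{\log\Nv}{\sqrt{\det\Lambda_n}}\ll_e\sum_{N\in\mathcal N}\frac{J_v(N)}N.
$$
\end{lemma}

\begin{proof}
For $n\in\mathcal L$, let $N_n\leq2X$ be the least degree of a non-zero element of $\Lambda_n$. Reduction theory for binary forms gives $\det\Lambda_n\geq3N_n^2$. Take $\mathcal N=\{N_n:n\in\mathcal L,\ n\leq n_0\}$.

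By \eqref{GK} we have $\log\Nv\leq J_v(N_n)$. This disposes of the fewer than $2e$ terms with $n<n_0$.

If other terms occur, then $n_0\in\mathcal L$. Let $m\geq n_0$ be the largest integer for which $\Lambda_m=\Lambda_{n_0}$. An isogeny of degree $N_{n_0}$ lies in $H_m$, so \eqref{GK} shows that $m$ is finite and that
\begin{equation}\label{charge}
m\log\Nv\leq J_v(N_{n_0}).
\end{equation}
By \eqref{GM}, some $\varphi\in\Lambda_{n_0}$ has $\ord_v o(\varphi)=m$, and for $n>m$ its order in $\Lambda_{n_0}/\Lambda_n$ is at least $p^{(n-m)/e}$. Therefore
$$
\sum_{n\geq n_0}\frac1{\sqrt{\det\Lambda_n}}\leq\frac1{\sqrt{\det\Lambda_{n_0}}}\Bigl(m+\sum_{k\geq1}2^{-k/e}\Bigr)\ll_e\frac m{N_{n_0}}.
$$
Multiply by $\log\Nv$ and apply \eqref{charge}.
\end{proof}

\subsection{The contribution of one place}

Put $\epsilon_v=1$ if $E_2$ is supersingular at $v$, and $\epsilon_v=0$ otherwise.

\begin{proposition}\label{prop:local}
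Let $\mathcal A$ be a set of squarefree integers in $[1,2X]$, and let $v$ be a place where both curves have good reduction. There are an integer $M_v$ and a set $\mathcal N_v$ of at most $2D$ integers in $[1,2X]$ such that
$$
\sum_{\substack{N\in\mathcal A\\N\neq M_v}}I_v(N)\ll X\sum_{N\in\mathcal N_v}\frac{J_v(N)}N+X^{3/2}\,\frac{\log p}{\sqrt p}+\epsilon_vX^2\,\frac{\log p}p.
$$
The implied constant depends only on $K$.
\end{proposition}

\begin{proof}
Let $V_n$ be the set of $\varphi\in H_n$ with $\deg\varphi\in\mathcal A$. Let $\Pi_n$ be its $\Q$-span, of dimension $r_n$, and put $\Lambda_n=H_n\cap\Pi_n$. The sets $V_n$ decrease with $n$.

Two proportional isogenies of squarefree degree agree up to sign. Hence all the sets $V_n$ with $r_n=1$ consist of one and the same pair $\pm\varphi$. Put $M_v=\deg\varphi$, or $M_v=0$ if there is no such $n$. By \eqref{GK}, the sum to be estimated is at most
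$$
\log\Nv\sum_{r_n\geq2}\#V_n.
$$
All successive minima of $\Lambda_n$ are $O(\sqrt X)$, so $\Lambda_n$ has a fundamental domain of diameter $O(\sqrt X)$. Comparing volumes gives
$$
\#V_n\ll\frac{X^{r_n/2}}{\sqrt{\det\Lambda_n}}
$$
with an absolute constant.

The spaces $\Pi_n$ with $r_n=2$ are nested, so they coincide. Lemma \ref{lem:rank two} bounds their contribution by the first term in the proposition. By Lemma \ref{lem:high rank}, the levels with $r_n=3$ and $r_n=4$ contribute at most a constant times
$$
X^{3/2}\log\Nv\sum_{n\geq1}p^{-n/(2e)}+\epsilon_vX^2\log\Nv\sum_{n\geq1}p^{-n/e}.
$$
Now $\log\Nv\leq D\log p$, and $e=1$ for all but finitely many $v$. This gives the other two terms.
\end{proof}

\subsection{Supersingular primes}

Serre \cite{Se68} showed that the supersingular places of a curve without CM have density zero. That statement ignores the places of residue degree greater than one, which matter in Proposition \ref{prop:local}. We need the following variant.

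\begin{lemma}\label{lem:density}
The rational primes which lie below a place of supersingular reduction of $E_2$ have density zero.
\end{lemma}

\begin{proof}
We may assume that $K$ is Galois over $\Q$. Put $G=\mathrm{Gal}(\overline\Q/\Q)$ and $U=\mathrm{Gal}(\overline\Q/K)$. Fix a prime $\ell$ and let $\varrho:U\to\mathrm{PGL}(2,\Q_\ell)$ be the projective representation attached to $E_2$. Its image is open. Divide $G$ and $U$ by the intersection of the $G$-conjugates of $\ker\varrho$. Then $G$ is a compact $\ell$-adic Lie group, and it is the Galois group of an extension ramified at finitely many primes.

The Lie algebra of $G$ is a subalgebra of $\mathfrak{sl}_2^{\,D}$ which projects onto each factor. It is therefore a direct sum of ideals isomorphic to $\mathfrak{sl}_2$. The differential $d\varrho$ is injective on one of these ideals, say $\mathfrak s$, and vanishes on the others. In particular $\mathfrak s$ is stable under $\Ad(U)$.

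Put $k=12D$ and $F(g)=\varrho(g^k)$ for $g\in G$. The twelfth power of the Frobenius endomorphism of a supersingular curve is an integer. So, with finitely many exceptions, each prime in the lemma has a Frobenius element in $F^{-1}(1)$.

We claim that the differential of $F$ is non-zero at every $g$. Let $t\geq1$ be minimal with $\Ad(g)^t\mathfrak s=\mathfrak s$. Then $t$ divides $D$. Every automorphism of $\mathfrak{sl}_2$ has a non-zero fixed vector, so $\Ad(g)^t$ fixes some non-zero $Y\in\mathfrak s$. The derivative of $s\mapsto F(g)^{-1}F(g\exp sY)$ at $s=0$ is
$$
d\varrho\Bigl(\sum_{i=0}^{k-1}\Ad(g)^{-i}Y\Bigr)=\frac kt\,d\varrho(Y)\neq0,
$$
which proves the claim.

Hence the closed set $F^{-1}(1)$ has Haar measure zero. It is stable under conjugation by $U$, so the union of its $G$-conjugates is also closed and of measure zero. The Chebotarev density theorem (section I.2.2 of \cite{Se68}) finishes the proof.
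\end{proof}

\section{Proofs of main results}

\subsection{Proof of Theorem \ref{thm:count}}

If the curves are isogenous, every place of good reduction is counted. If both have CM, then by Deuring's criterion both are supersingular at the good places above any prime which is inert in both CM fields. Such primes have positive density, and supersingular curves in the same characteristic are isogenous, so $\pi_{E_1,E_2}(x)\gg x^{1/D}/\log x$. We may therefore assume that the curves are not isogenous and, after exchanging them, that $E_2$ does not have CM.

It is enough to prove the theorem over a finite extension $K'$ of $K$. Indeed, a place of $K'$ of norm at most $x$ lies above a place of $K$ of norm at most $x$, each place of $K$ occurs at most $[K':K]$ times, and only finitely many places of $K$ are bad. So we assume that both curves are semistable. The integral places are then exactly those where both have good reduction.

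Let $X$ be large, and let $\mathcal A$ be the set of squarefree $N\in(X,2X]$ which satisfy $\sigma(N)\leq10N$ and are $C$-regular, with $C$ as in Lemma \ref{lem:gap}. The interval contains $(6/\pi^2+o(1))X$ squarefree integers. Since $\sum_{N\leq2X}\sigma(N)/N\leq2\zeta(2)X$, fewer than $X/3$ of them have $\sigma(N)>10N$. Hence $\#\mathcal A\geq X/4$. By Proposition \ref{prop:global},
\begin{equation}\label{size of I}
X\log X\leq I(N)\leq C_2X\log X\qquad(N\in\mathcal A)
\end{equation}
for some constant $C_2$.

Let $S$ be the set of integral places which divide $\Phi_N(\alpha,\beta)$ for some $N\in\mathcal A$. We claim that $\#S\gg X$. Suppose that $\#S\leq\eta X$, where $0<\eta\leq1/8$. In what follows the implied constants do not depend on $\eta$.

Apply Proposition \ref{prop:local} to each $v\in S$, and remove all the integers $M_v$ from $\mathcal A$. At least $X/8$ integers remain. Summing the lower bound in \eqref{size of I} over them, we obtain
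\begin{equation}\label{three sums}
X^2\log X\ll X\sum_{v\in S}\sum_{N\in\mathcal N_v}\frac{J_v(N)}N+X^{3/2}\sum_{v\in S}\frac{\log p_v}{\sqrt{p_v}}+X^2\sum_{v\in S}\epsilon_v\frac{\log p_v}{p_v},
\end{equation}
where $p_v$ is the residue characteristic of $v$. Denote the three terms on the right by $\Sigma_2$, $\Sigma_3$ and $\Sigma_4$.

To bound $\Sigma_2$, let $\mathcal N$ be the union of the sets $\mathcal N_v$, so that $\#\mathcal N\leq2D\eta X$. The first part of Proposition \ref{prop:global} gives
$$
\sum_{v\in S}J_v(N)\leq\sum_{m^2\mid N}I(N/m^2)\ll\sigma(N)\log2N.
$$
By the Cauchy--Schwarz inequality and the standard bound $\sum_{N\leq2X}(\sigma(N)/N)^2\ll X$,
$$
\Sigma_2\ll X\log X\sum_{N\in\mathcal N}\frac{\sigma(N)}N\ll X\log X\cdot(\eta X)^{1/2}X^{1/2}=\sqrt\eta\,X^2\log X.
$$

In $\Sigma_3$, the places with $p_v\leq X\log X$ contribute $O(\sqrt{X\log X})$ to the inner sum, by Chebyshev's estimate. Each of the others contributes $O(\sqrt{(\log X)/X})$, and there are at most $X$ of them. Hence
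$$
\Sigma_3\ll X^2\sqrt{\log X}.
$$

In $\Sigma_4$, the places with $p_v\leq X$ contribute $o(\log X)$ to the inner sum, by Lemma \ref{lem:density} and partial summation. Each of the others contributes at most $(\log X)/X$. Hence
$$
\Sigma_4\leq(\eta+o(1))X^2\log X.
$$

Now \eqref{three sums} reads $1\ll\sqrt\eta+o(1)$ as $X\to\infty$. This is false for a small enough fixed $\eta$ and all large $X$, which proves the claim.

By \eqref{GK}, the reductions are isogenous at every $v\in S$. By \eqref{size of I}, every $v\in S$ satisfies $\log\Nv\leq C_2X\log X$. Given a large $x$, take $X=\log x/(C_2\log\log x)$. Then all places of $S$ have norm at most $x$, and $\pi_{E_1,E_2}(x)\geq\#S\gg X$. \qed

\subsection{Proof of Corollary \ref{cor:field}}

As in the preceding proof, we may enlarge the ground field. Choose it so that some curve $E_1$ with CM by $L$ is defined over it. The field $L$ embeds in the endomorphism algebra of every good reduction of $E_1$, and this algebra is an isogeny invariant. Apply Theorem \ref{thm:count} to $E_1$ and $E$. \qed

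\subsection{Proof of Theorem \ref{thm:formula}}

By Proposition \ref{prop:global}, it suffices to show that the integers $N$ in question are $C$-regular for a fixed $C$. Fix an embedding $\iota$, and write $z=z_\iota$ and $w=w_\iota$.

The complex conjugate of $\C/(\Z+\tau\Z)$ is $\C/(\Z+(-\bar\tau)\Z)$. An isogeny of degree $d$ between these two curves therefore gives an integer matrix of determinant $-d$ which fixes $\tau$. In both cases of the theorem we obtain integer matrices $s_1,s_2$ with
$$
s_1z=z,\qquad s_2w=w,\qquad\det s_i=-d_i.
$$
In case (i) we have $d_1=d_2=1$, and in case (ii) the product $d_1d_2$ is not a square.

Let $\gamma$ be a primitive matrix of determinant $N$ with $\dist(z,\gamma w)=\rho_N$. We may assume that $\rho_N\leq1$, so that the entries of $\gamma$ are $O(\sqrt N)$. Put
$$
\delta=\gamma^*s_1\gamma s_2.
$$
Then $\det\delta=N^2d_1d_2$, and
$$
\dist(\delta w,w)=\dist(s_1\gamma w,\gamma w)\leq\dist(s_1\gamma w,s_1z)+\dist(z,\gamma w)=2\rho_N.
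$$
If $\delta$ is not scalar, Lemma \ref{lem:displacement} gives the required lower bound for $\rho_N$. A scalar integer matrix has square determinant, so this settles case (ii).

In case (i), suppose that $\delta$ is scalar. Each $s_i$ is an orientation-reversing isometry with a fixed point, hence a reflection. So $s_i$ has trace zero and $s_i^2=1$. From $\delta=\pm N$ we get
$$
s_1\gamma=\pm\gamma s_2.
$$
Let $P_i$ be a matrix whose columns are primitive integer eigenvectors of $s_i$ for the eigenvalues $1$ and $-1$. These matrices do not depend on $N$. Since $\gamma$ carries eigenvectors of $s_2$ to eigenvectors of $s_1$, we have $\gamma P_2=P_1Q$ for a diagonal or antidiagonal integer matrix $Q$. Its non-zero entries $m,m'$ satisfy
$$
|m|,|m'|\ll\sqrt N,\qquad N\,|\det P_2|=|mm'|\,|\det P_1|.
$$
Moreover $\gcd(m,m')$ divides every entry of $P_1QP_2^*=(\det P_2)\gamma$. As $\gamma$ is primitive, $\gcd(m,m')$ divides $\det P_2$. Hence every prime power dividing $N$ is at most
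$$
|\det P_1|\,|\det P_2|\max(|m|,|m'|)\leq C_0\sqrt N
$$
for a suitable constant $C_0$, which we take large enough for all $\iota$. This contradicts the hypothesis on $N$. So $\delta$ is not scalar, and case (i) follows. \qed

\subsection{Proof of Corollary \ref{cor:units}}

Let $\beta'$ be a root of $\Phi_N(X,\beta)$ such that $\beta'-\alpha$ is a unit, where $N$ is a prime power in case (i). We must bound $N$. By the preceding proof we may assume that $N$ is $C$-regular.

Since $E_2$ does not have CM, its quotients by distinct cyclic subgroups of order $N$ have distinct $j$-invariants. The group $\mathrm{GL}(2,\widehat\Z)$ permutes these subgroups transitively. Serre's theorem therefore gives $[K(\beta'):K]\gg\psi(N)$.

The number $1/(\beta'-\alpha)$ is an algebraic integer, so its Weil height is at most
$$
\frac1{[K(\beta'):\Q]}\sum_\iota\sum_{\gamma\in\mathcal C_N}\log^+\frac1{|j(\gamma w_\iota)-j(z_\iota)|}\ll\sum_\iota T_Nf_\iota(w_\iota),
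$$
where $f_\iota=\frac12\log\bigl(1+|j-j(z_\iota)|^{-2}\bigr)$. By Lemma \ref{lem:equi} the right-hand side is bounded. Hence the Weil height of $\beta'$ is bounded, and so is $N$, by the theorem of Szpiro and Ullmo stated in section \ref{sec:nonCM}. \qed

\section{Examples}

\subsection{Two curves over $\Q$}

Let $\alpha,\beta\in\Z$ be the $j$-invariants of non-isogenous curves, not both with CM. Then $I(N)=\log|\Phi_N(\alpha,\beta)|$. For every prime $\ell$, Theorem \ref{thm:formula} gives
$$
\log|\Phi_\ell(\alpha,\beta)|=6\ell\log\ell+\bigl(12h(E_1)+12h(E_2)+c_0\bigr)\ell+O\bigl(\ell^{24/25}\bigr).
$$
In particular $\Phi_\ell(\alpha,\beta)=\pm1$ for only finitely many $\ell$. For every other prime $\ell$, there is a prime $p$ such that the curves over $\overline{\mathbb F}_p$ with invariants $\alpha$ and $\beta$ are $\ell$-isogenous.

\subsection{A pair for which every degree is allowed}

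Let $t$ be a root of $T^2-T+4096$, and put
$$
\alpha=1,\qquad\beta=\frac{(t+16)^3}t=48t-3327=-3303\pm24\sqrt{-16383}.
$$
Since $\bar t=4096/t$, we have $\bar\beta=(t+256)^3/t^2$. The usual parametrization of $X_0(2)$ then shows that $\Phi_2(\beta,\bar\beta)=0$. So we may take $d_1=1$ and $d_2=2$ at both embeddings.

The number $1$ is not among the thirteen rational singular moduli. Nor is $\beta$ a singular modulus, because it has no real conjugate. The curves are not isogenous: if $\gamma w=z$, then the non-scalar matrix $\gamma^*s_1\gamma s_2$ would fix $w$, and $E_2$ would have CM.

Thus case (ii) applies to this pair of curves without CM. Formula \eqref{asymptotic} holds for all $N$, and $\beta'-1$ is a unit for only finitely many $\beta'$ in the isogeny class of $\beta$.

\subsection{The remaining degrees}\label{sec:remaining}

Let $\alpha$ and $\beta$ be rational numbers greater than $1728$, belonging to non-isogenous curves without CM. We may take $z=iy_1$ and $w=iy_2$. For coprime positive integers $a$ and $d$, the matrix $\bigl(\begin{smallmatrix}a&0\\0&d\end{smallmatrix}\bigr)$ commutes with the reflection in the imaginary axis, and it shows that
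$$
\rho_{ad}(z,w)\leq\left|\log\frac{y_1}{y_2}-\log\frac ad\right|.
$$
To prove \eqref{asymptotic} for all $N$ by our method, one would have to exclude extremely good rational approximations to $y_1/y_2$. This is a question about a quadratic expression in the periods of the two curves, to which \eqref{Masser} does not apply, and we leave it open. By Lemma \ref{lem:gap}, it affects at most one degree in each interval $(X,2X]$.

\end{document}
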